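\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ovl}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\bdy}{\partial}
\newcommand{\lam}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\std}{{\mathrm{std}}}
\DeclareMathOperator{\dist}{dist}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{question}[theorem]{Question}

\begin{document}

\begin{abstract}
We construct a smooth totally real disk in $\C^2$ whose rational hull has interior, although no Riemann surface and no closed positive current is attached to it. Thin neighborhoods of the disk give an open set of strictly pseudoconvex balls which are not rationally convex and again have nothing attached. Thus the argument principle is not the only obstruction to rational convexity, even for the simplest smooth sets. The disk is Lagrangian for a symplectic form taming the complex structure, so the Duval--Sibony theorem fails for taming forms. More generally, in every K\"ahler manifold of dimension at least two, taming does not imply compatibility relative to a Lagrangian submanifold.
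\end{abstract}

\title{Rational Convexity and Tamed Lagrangian Surfaces in $\C^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\tableofcontents

\section{Introduction}

The {\em rational hull} $r(K)$ of a compact set $K\subset\C^n$ consists of those points $p$ for which every polynomial vanishing at $p$ has a zero on $K$. One says that $K$ is {\em rationally convex} when $r(K)=K$. The classical way to locate points of $r(K)$ is the argument principle, as in the work of Stolzenberg \cite{stolz1}. Suppose that the boundary of a compact Riemann surface $S$ lies in $K$ and is null-homologous there. A polynomial without zeros on $K$ then has no zeros on $S$, and so $S\subset r(K)$.

No converse is to be expected for wild sets, whose hulls need not contain any analytic disks \cite{stolz2,izzo}. For smooth sets it is natural to hope for one, especially if Riemann surfaces are allowed to degenerate to currents.

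\begin{question}\label{mainquestion}
Let $K\subset\C^2$ be a compact totally real surface or the closure of a strictly pseudoconvex domain. If $K$ is not rationally convex, is there a Riemann surface, or at least a closed positive current, attached to $K$ along a null-homologous boundary?
\end{question}

The standard examples behave in this way, among them Wermer's totally real disk \cite{hw} and Rudin's Klein bottle \cite{ags}. Duval and Gayet \cite{dg} proved that the answer is positive for all unknotted totally real tori in the unit sphere. For {\em polynomial} hulls, Duval and Sibony \cite{ds} found a totally real disk with non-trivial hull and no attached Riemann surfaces, but their disk is rationally convex.

There is also a symplectic reason to expect a positive answer. It starts from the following criterion.

\begin{theorem}{\normalfont (Duval \cite{duval}, Duval--Sibony \cite{ds}, Nemirovski \cite{nem})}\label{dstheorem}
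A compact totally real submanifold of $\C^n$ is rationally convex precisely when it is isotropic for some K\"ahler form on $\C^n$. For the closure of a strictly pseudoconvex domain, the corresponding condition is that $dd^c\phi$ be the restriction of a K\"ahler form on $\C^n$, for some strictly plurisubharmonic defining function $\phi$.
\end{theorem}

The topological study of rationally convex domains rests on this criterion. Cieliebak and Eliashberg \cite{ce} used it to describe their diffeomorphism types for $n\geq3$. For $n=2$, Nemirovski and Siegel \cite{ns} determined which disk bundles occur, and Mark and Tosun \cite{mt} excluded positively oriented Brieskorn spheres as boundaries.

Recall that a real $2$-form $\omega$ {\em tames} the complex structure $i$ if $\omega(v,iv)>0$ for all $v\neq0$. By Sullivan's duality \cite{sullivan}, the currents of Question~\ref{mainquestion} are exactly what obstructs the conditions of Theorem~\ref{dstheorem} once ``K\"ahler'' is relaxed to ``symplectic and taming'' (see \S\ref{currentsection}). So Question~\ref{mainquestion} is a relative form of Donaldson's question \cite{donaldson} whether a taming form can be exchanged for a compatible one. The exchange is possible on compact complex surfaces \cite{lz}, and a recent preprint \cite{openai} extends this to all closed almost complex $4$-manifolds.

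We show that the answer to Question~\ref{mainquestion} is nevertheless negative, already for disks and balls.

\begin{notation}
A Riemann surface {\em attached} to a compact set $K$ is a non-constant continuous map of a connected compact bordered Riemann surface, holomorphic in the interior, which sends the boundary into $K$ and whose image is not contained in $K$. A current {\em attached} to $K\subset\C^2$ is a non-zero closed positive $(1,1)$-current on $\C^2\setminus K$ with bounded support. Its boundary is called {\em null-homologous} if the current is exact on $\C^2\setminus K$.
\end{notation}

\begin{theorem}\label{maintheorem}
There is a smoothly embedded closed totally real disk $D\subset\C^2$ with the following properties.
\begin{enumerate}
\item The rational hull of $D$ has non-empty interior.
\item $D$ is Lagrangian for a symplectic form on $\C^2$ which tames $i$ and equals $\omega_\std$ outside a compact set.
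\item No Riemann surface and no current is attached to $D$. Moreover, every neighborhood $V$ of $D$ contains a neighborhood $U$ such that all compact Riemann surfaces with boundary in $U$ lie in $V$.
\end{enumerate}
\end{theorem}

By the last assertion, no point of $r(D)\setminus D$ can even be approached by Riemann surfaces whose boundaries converge to $D$. For domains the phenomenon survives perturbation, so a genericity assumption will not remove it.

\begin{theorem}\label{balltheorem}
There is a strictly pseudoconvex domain $W\subset\C^2$, with $\ovl W$ diffeomorphic to the closed ball, such that $\ovl W$ is not rationally convex and has no attached Riemann surfaces or currents. The same holds for all $C^2$-small smooth perturbations of $W$.
\end{theorem}

Since a Lagrangian disk can be placed inside any Lagrangian, the relative version of Donaldson's question fails everywhere.

\begin{theorem}\label{kahlertheorem}
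Let $L$ be a Lagrangian submanifold of a K\"ahler manifold $(Y,J,\Omega)$ of complex dimension $n\geq2$, and let $U\subset Y$ be an open set meeting $L$. Then there is a diffeomorphism $f$, isotopic to the identity with support in $U$, such that $\Omega$ tames $f^*J$ but $L$ is not Lagrangian for any K\"ahler form on $(Y,f^*J)$.
\end{theorem}

These results add nothing to the list of diffeomorphism types of rationally convex domains, and we do not settle the general classification problem posed in \cite{ns}. In fact the new obstruction can always be removed by an isotopy: every {\em topological} obstruction, such as those of \cite{ns,mt}, is accompanied by an attached current (Corollary~\ref{isotopycorollary}). We also do not prove that the disk of Theorem~\ref{maintheorem} is itself stable under perturbation.

The examples come from a distinction in plane convexity. On $(\C^*)^2$, torus-invariant K\"ahler potentials correspond to convex functions on $\R^2$, whereas taming forms arise from arbitrary {\em monotone} maps $\R^2\to\R^2$. Gradients of convex functions satisfy the stronger condition of cyclic monotonicity \cite{rock}. Three segments arranged in a pinwheel, the familiar picture behind non-regular subdivisions, separate the two notions. A monotone map can take three different constant values on the segments, while a convex function which is affine on each of them is affine on their convex hull.

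The tubes over these segments are neither totally real nor simply connected, and many annuli are attached to them. The main work, done in \S\ref{constructionsection}, is to replace the tubes by a finite union $\Sigma$ of totally real disks which imposes almost the same constraint on every plurisubharmonic function, invariant or not. We find interior points of $r(\Sigma)$ in \S\ref{hullsection} and construct the taming form in \S\ref{tamingsection}. The three theorems are deduced in \S\ref{finalsection}.

\section{Taming forms and closed currents}\label{currentsection}

We write $d^cu=-du\circ i$, so that $dd^cu=\Delta u\,dx\wedge dy$ on $\C$. For $a<b$ we fix a smooth convex function $g_{a,b}:\R\to\R$ which is constant on $(-\infty,a]$ and equals the identity on $[b,\infty)$. In particular $0\leq g_{a,b}'\leq1$.

\begin{lemma}\label{infinitylemma}
Let $K$ be a compact subset of an open ball $B\subset\C^n$, and let $\lam$ be a $1$-form on $\C^n$ such that $d\lam$ tames $i$ on $\ovl B$. Then $\lam$ can be changed away from $K$ so that $d\lam$ tames $i$ everywhere and is a constant multiple of $\omega_\std$ outside a compact set.
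\end{lemma}

\begin{proof}
Say $B=\{|z|^2<b\}$ and $K\subset\{|z|^2<a\}$ with $a<b$. Take $\chi\lam+C\,d^cg_{a,b}(|z|^2)$, where $\chi$ has compact support and equals $1$ on $\ovl B$, and $C$ is large.
\end{proof}

The next statement is a relative form of the duality argument of Sullivan \cite{sullivan} and Harvey--Lawson \cite{hl}.

\begin{proposition}\label{dualityproposition}
Let $\phi$ be a smooth strictly plurisubharmonic function on an open subset of $\C^2$ such that $K=\{\phi\leq0\}$ is compact and non-empty. The following are equivalent.
\begin{itemize}
\item[(a)] Every compactly supported positive $(1,1)$-current on $\C^2$ which is closed on $\C^2\setminus K$ vanishes there.
\item[(b)] There is a $1$-form $\lam$ on $\C^2$ such that $d\lam$ tames $i$ and $\lam=d^c\phi$ near $K$.
\item[(c)] No current is attached to $K$.
\end{itemize}
When they hold, every neighborhood $V$ of $K$ contains a neighborhood $U$ such that all compact Riemann surfaces with boundary in $U$ lie in $V$. In particular, no Riemann surface is attached to $K$.

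The three conditions remain equivalent if one considers only currents that are exact on $\C^2\setminus K$ in {\rm(a)} and {\rm(c)}, and asks only for $d\lam=dd^c\phi$ near $K$ in {\rm(b)}.
\end{proposition}

\begin{proof}
Clearly (c) implies (a).

Assume (a) and choose an open ball $B\supset K$. Let $\mathcal V$ be the vector space of forms $d\beta$, where $\beta$ is a smooth $1$-form on $\C^2$ equal near $K$ to a real multiple of $d^c\phi$. Suppose that $\mathcal V$ misses the open convex cone of continuous $2$-forms on $\ovl B$ which tame $i$. The Hahn--Banach theorem then gives a non-zero current $T$, supported in $\ovl B$, which vanishes on $\mathcal V$ and is non-negative on the cone. Thus $T$ is a positive $(1,1)$-current, closed on $\C^2\setminus K$. By (a) it is supported in $K$, so it is positive on any form equal to $dd^c\phi$ near $K$. This is a contradiction, since $\mathcal V$ contains such forms. Hence some element of $\mathcal V$ tames $i$ on $\ovl B$. The corresponding multiple is positive, and Lemma~\ref{infinitylemma} gives (b).

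Assume (b). After shrinking the domain of $\phi$, the sets $\{\phi\leq\delta\}$ with small $\delta>0$ form a basis of compact neighborhoods of $K$. Define $\lam_\delta$ to be $d^cg_{\delta,2\delta}(\phi)$ on $\{\phi\leq3\delta\}$ and $\lam$ elsewhere. This form vanishes on $\{\phi\leq\delta\}$. Its differential is non-negative on complex lines and tames $i$ outside $\{\phi\leq2\delta\}$. A current attached to $K$ annihilates $d\lam_\delta$, so it is supported in $\{\phi\leq2\delta\}$. Letting $\delta\to0$ proves (c). In the same way, Stokes' theorem confines a compact Riemann surface with boundary in $\{\phi<\delta\}$ to $\{\phi\leq2\delta\}$.

For the last assertion, enlarge $\mathcal V$ to all closed forms equal near $K$ to a multiple of $dd^c\phi$. Now $T$ annihilates every closed form with compact support in $\C^2\setminus K$, so it is exact there. In the other direction, the same use of $g_{\delta,2\delta}$ gives a closed $2$-form on $\C^2$ vanishing near $K$. Cutting off its primitive far away shows that it is annihilated by exact currents with bounded support, and we conclude as before.
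\end{proof}

\begin{corollary}\label{isotopycorollary}
A strictly pseudoconvex domain in $\C^2$ is isotopic to one with rationally convex closure if and only if it is isotopic to a strictly pseudoconvex domain whose closure has no attached currents with null-homologous boundary.
\end{corollary}

\begin{proof}
A rationally convex closure has no such currents, by Theorem~\ref{dstheorem} and Proposition~\ref{dualityproposition}. Conversely, let $\ovl W$ have none, and let $\phi$ be a strictly plurisubharmonic Morse defining function. After scaling $\phi$, Proposition~\ref{dualityproposition} and Lemma~\ref{infinitylemma} extend $dd^c\phi$ to a taming symplectic form which is standard outside a compact set. The segment joining this form to $\omega_\std$ consists of taming forms. By Moser's argument the inclusion of $\ovl W$ is therefore isotopic to a symplectic embedding $(\ovl W,dd^c\phi)\to(\C^2,\omega_\std)$. According to \cite[Theorem 1.5(b)]{ce}, a strictly pseudoconvex domain with this property is isotopic to one with rationally convex closure.
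\end{proof}

\section{Constructions}\label{constructionsection}

In this section $z=x_1+iy_1$ and $w=x_2+iy_2$ are coordinates on $\C^2$. We write $\Delta_z$ and $\Delta_w$ for the Laplacians in the two variables and $\Delta$ for their sum. Functions are integrated against Lebesgue measure unless another measure is shown.

\begin{definition}
A smooth plurisubharmonic function $u$ is {\em adapted} to a surface $\Sigma$ if the pullback of $dd^cu$ to $\Sigma$ is zero.
\end{definition}

Our first aim is to build surfaces for which $\Delta_zu$ has to be small whenever $u$ is adapted.

\subsection{A local estimate}

Let $B_s$ denote the ball of radius $s$ about the origin, and let $\R^2=\{y_1=y_2=0\}$.

\begin{lemma}\label{locallemma}
Let $\psi$ be a smooth function on $\R^2$ supported in $[-3,3]^2$. There is a constant $C$ such that every smooth plurisubharmonic function $u$ on $B_{10}$ satisfies
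\begin{align*}
\left|\int_{\R^2}\psi\,dd^cu\right|+\int_{-4}^4\left(\int_{|z|\leq4}\Delta_zu(z,t)\right)dt\;\leq\;C\int_{B_{10}}\Delta u.
\end{align*}
\end{lemma}

\begin{proof}
By homogeneity it suffices to bound the left side when $\int_{B_{10}}\Delta u\leq1$. Below, ``bounded'' means bounded independently of $u$. The inequality involves only $dd^cu$, so we begin by choosing a good potential.

Let $v$ be the Newton potential of $\chi\Delta u$, where $\chi$ is a cutoff function on $B_{10}$ equal to $1$ on $B_9$. The Newton kernel of $\R^4$ is a multiple of $|\xi|^{-2}$, which is locally integrable in dimension three. Hence $v$ is bounded in $L^1(B_{10})$ and in $L^1(\Pi\cap B_{10})$ for every real hyperplane $\Pi$. The coefficients of $dd^c(u-v)$ are harmonic on $B_9$. They are bounded as distributions, because the coefficients of $dd^cu$ are dominated by $\Delta u$. By the mean value property they are bounded on $B_8$, as are their derivatives of any given order. Solving $d$ and $\ovl\bdy$ on a ball, we get $dd^c(u-v)=dd^cv'$ on $B_7$ with $v'$ bounded. Replacing $u$ by $v+v'$, we may assume that $u$ is bounded in $L^1(\Pi\cap B_7)$ for every $\Pi$.

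On the hyperplane $\{y_2=0\}$ the operator $\Delta_z$ is tangential, and $\Delta_zu\geq0$. Moving $\Delta_z$ onto a cutoff function bounds the second term of the inequality. The same bound holds with $z$ and $w$ exchanged.

For the first term, integration by parts gives
\begin{align*}
\int_{\R^2}\psi\,dd^cu=\int_{\R^2}\left(\psi_{x_1}u_{y_2}-\psi_{x_2}u_{y_1}\right).
\end{align*}
Put $f=\psi_{x_2}(x_1,x_2)\,\kappa(y_1)$, where $\kappa$ is supported in $(-1,1)$ and equals $1$ near $0$. Since $f_{y_1}=0$ along $\R^2$, Green's formula in the variable $z$ gives
\begin{align*}
-\int_{\R^2}\psi_{x_2}u_{y_1}=\int_{\{y_1>0,\;y_2=0\}}\left(f\,\Delta_zu-u\,\Delta_zf\right).
\end{align*}
Both terms on the right have already been bounded. The integral of $\psi_{x_1}u_{y_2}$ is treated symmetrically.
\end{proof}

\subsection{Slit cylinders}

Fix open rectangles $G'\Subset G\subset\C$. Let $p=(a,b)\in\C^2$ and $\ell>0$ be such that the disk $\{|z-a|\leq4\ell\}$ lies in $G\setminus\ovl{G'}$. Choose a smooth isotopy of smoothly embedded closed disks $E_t\subset G$, $t\in[-4,4]$, such that
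\begin{itemize}
\item $\bdy E_t$ contains the segment $a+[-2\ell,2\ell]$ for all $t$;
\item $E_t\subset\{|z-a|\leq4\ell\}$ for $t\leq-2$;
\item $E_t\supset G'$ for $t\geq-1$.
\end{itemize}
To obtain it, push a finger out of the small disk, away from the segment, and inflate the tip of the finger until it covers $G'$. The cylinder
\begin{align*}
\mathcal C=\{(z,\,b+\ell t)\;:\;z\in\bdy E_t,\ |t|\leq4\}
\end{align*}
is totally real. Indeed, its tangent planes lie in $\C\times\R$ and differ from $\C\times\{0\}$, the only complex line in that hyperplane.

\begin{definition}
A {\em slit cylinder of size $\ell$ at $p$} is a smooth closed disk in $\mathcal C\setminus\{z=a\}$ which contains all points of $\mathcal C$ with $|t|\leq3$ and $z\notin a+(-\ell,\ell)$.
\end{definition}

The slit detaches the holomorphic disks $E_t\times\{b+\ell t\}$ from the surface. Their areas are still controlled by what happens in a small ball around $p$.

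\begin{lemma}\label{slitlemma}
There is an absolute constant $C_0$ with the following property. Let $H\subset\C$ be an open set such that $G\times H$ contains the ball $B(p,10\ell)$. If a function $u$ on $G\times H$ is adapted to a slit cylinder of size $\ell$ at $p$, then
\begin{align*}
\int_0^1\left(\int_{G'}\Delta_zu(z,b+\ell t)\right)dt\;\leq\;\frac{C_0}{\ell^2}\int_{B(p,10\ell)}\Delta u.
\end{align*}
\end{lemma}

\begin{proof}
Both sides are invariant under translations and dilations, so let $p=0$ and $\ell=1$. Put
\begin{align*}
A(t)=\int_{E_t}\Delta_zu(z,t)=\int_{E_t\times\{t\}}dd^cu\;\geq\;0,
\end{align*}
and write the pullback of $dd^cu$ to $\R^2$ as $h(x,t)\,dx\wedge dt$. Apply Stokes' theorem to the solid cylinder between two levels $t<t'$ in $[-3,3]$. As $u$ is adapted, the only part of $\mathcal C$ which contributes is the flat rectangle $[-1,1]\times[t,t']$. Moreover $h=0$ for $1\leq|x|\leq2$ and $|t|\leq3$. Therefore, with a fixed sign,
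\begin{align*}
A'(t)=\pm\int\chi(x)h(x,t)\,dx\qquad(|t|<3),
\end{align*}
where $\chi$ is a fixed function supported in $(-2,2)$ and equal to $1$ on $[-1,1]$.

Fix a smooth function $\tau$ supported in $(-3,3)$ with $\tau'\geq0$ on $[-3,-2]$, $\tau'\leq0$ on $[-2,3]$, and $\tau'=-1$ on $[0,1]$. Then
\begin{align*}
\int_0^1A\,dt\;\leq\;-\int_{-2}^3\tau'A\,dt\;=\;\int_{-3}^3\tau A'\,dt+\int_{-3}^{-2}\tau'A\,dt.
\end{align*}
Lemma~\ref{locallemma} with $\psi=\chi(x)\tau(t)$ bounds both terms on the right, since $E_t\subset\{|z|\leq4\}$ for $t\leq-2$. Finally, $E_t\supset G'$ for $t\in[0,1]$.
\end{proof}

\subsection{Combs}\label{combsubsection}

We now use many slit cylinders at once. Fix
\begin{itemize}
\item open rectangles $G'\Subset G$ in the $z$-plane and $H'\Subset H$ in the $w$-plane;
\item a compact set $Q\subset G'\times H'$;
\item an open set $F\subset G$ which meets both $G'$ and $G\setminus\ovl{G'}$;
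\item a closed square $a_0+c\,([0,1]+i[0,1])$ inside $F\setminus\ovl{G'}$.
\end{itemize}
Let $M$ be a large integer and $\ell=M^{-2}$. Consider the pairs $(j,k)\in\Z^2$ for which the square $\ell\,([j,j+1]+i[k,k+1])$ meets $H'$. Pick any point $b_{jk}$ in this square, and put
\begin{align*}
a_{jk}=a_0+\frac{c}{M}\,(j'+ik'),\qquad p_{jk}=(a_{jk},b_{jk}),
\end{align*}
where $j',k'\in\{0,\dots,M-1\}$ are the residues of $j,k$ modulo $M$.

\begin{definition}
A {\em comb of order $M$} is a union of slit cylinders of size $\ell$, one at each of the points $p_{jk}$.
\end{definition}

The purpose of the residues is to keep the points $p_{jk}$ much further apart than $\ell$. If two distinct pairs of indices are congruent modulo $M$, the second coordinates of the points differ by at least $(M-1)\ell$. Otherwise the first coordinates differ by at least $c/M$. So there is a constant $c'>0$ such that, for large $M$, the balls $B(p_{jk},c'/M)$ are disjoint and lie in $F\times H$.

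\begin{proposition}\label{combproposition}
Let $\eta>0$. If $M$ is large enough, then every function $u$ on $G\times H$ adapted to a comb of order $M$ satisfies
\begin{align*}
\int_Q\Delta_zu\;\leq\;\eta\int_{F\times H}\Delta u.
\end{align*}
\end{proposition}

It is essential that the right side involves only $F\times H$, because we will have no control over $u$ near the rest of the comb. The second half of the proof is a Hartogs-type estimate, in the spirit of Oka's inequality for currents \cite{fs}.

\begin{proof}
Write $m=\int_{F\times H}\Delta u$, which we may assume finite. Let $\mu$ be the measure on the $w$-plane which spreads mass $\ell^2$ uniformly over each segment $b_{jk}+[0,\ell]$. By Lelong's monotonicity formula, $s^{-2}\int_{B(p,s)}\Delta u$ is a non-decreasing function of $s$. Combining this with Lemma~\ref{slitlemma}, we obtain for large $M$
\begin{equation}\label{muestimate}
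\begin{split}
\int\left(\int_{G'}\Delta_zu\right)d\mu(w)&\leq C_0\sum_{j,k}\int_{B(p_{jk},10\ell)}\Delta u\\
&\leq C_0\left(\frac{10\ell}{c'/M}\right)^2\sum_{j,k}\int_{B(p_{jk},c'/M)}\Delta u\;\leq\;\frac{C_1}{M^2}\,m,
\end{split}
\end{equation}
where $C_1$ is independent of $M$ and $u$.

It remains to pass from $\mu$ to Lebesgue measure. Let $P$ be the logarithmic potential of the difference between Lebesgue measure on the union of our squares and $\mu$. It is continuous, and $\Delta P=1-\mu$ on $H'$. Each square has the same mass as its segment. Hence a square at distance $d\geq10\ell$ from $w$ contributes $O(\ell^3/d)$ to $P(w)$, while each of the boundedly many closer squares contributes $O(\ell^2|\log\ell|)$. Summing, we find that $\sup_H|P|=O(\ell)$.

Choose smooth functions $\alpha$ on $G'$ and $\beta\leq0$ on $H'$, and a constant $C_2$, such that
\begin{itemize}
\item $\alpha\geq2$ on the projection of $Q$, $\alpha\leq-1$ outside a compact subset of $G'$, $\Delta\alpha\geq-C_2$, and $\Delta\alpha=0$ outside $F$;
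\item $\beta=0$ on the projection of $Q$, $\beta=-1-\max\alpha$ outside a compact subset of $H'$, and $\Delta\beta\geq-C_2$.
\end{itemize}
For $\alpha+2$ one can take a large multiple of the positive Green potential in $G'$ of a bump function supported in $F\cap G'$. These choices do not depend on $M$.

Let $\Gamma>C_2$, and let $M$ be so large that $\Gamma|P|\leq1/2$ on $H$. The function
\begin{align*}
\rho(z,w)=\alpha(z)+\beta(w)+\Gamma P(w)
\end{align*}
is at least $3/2$ on $Q$ and at most $-1/2$ outside a compact subset of $G'\times H'$. With $g=g_{0,1}$, the function $g(\rho)$ is constant outside this compact set, and $dd^cg(\rho)\geq g'(\rho)\,dd^c\rho$. Since $dd^cu$ is closed and semipositive, and $\rho$ has no mixed derivatives,
\begin{align*}
0=\int dd^cg(\rho)\wedge dd^cu&\geq\int g'(\rho)\Big(\Delta\alpha\cdot\Delta_wu+(\Delta\beta+\Gamma-\Gamma\mu)\cdot\Delta_zu\Big)\\
&\geq-C_2m+(\Gamma-C_2)\int_Q\Delta_zu-\Gamma\int\left(\int_{G'}\Delta_zu\right)d\mu(w).
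\end{align*}
To justify the computation, carry it out with $P$ and $\mu$ mollified and pass to the limit in the last line. Together with \eqref{muestimate} it yields
\begin{align*}
\int_Q\Delta_zu\;\leq\;\frac{C_2+\Gamma C_1M^{-2}}{\Gamma-C_2}\;m.
\end{align*}
Choosing first $\Gamma$ and then $M$ large makes the coefficient smaller than $\eta$.
\end{proof}

\subsection{The pinwheel}\label{pinwheelsubsection}

Let $R$ be the rotation of the $(y_1,y_2)$-plane by $2\pi/3$, and put $I_s=[-1,5]\times\{s\}$. The {\em pinwheel} is the union of the segments $I_{-1}$, $RI_{-1}$ and $R^2I_{-1}$. We need three of its properties.
\begin{enumerate}
\item The segments are disjoint. They lie on the lines extending the sides of an equilateral triangle with two vertices $(\pm\sqrt3,-1)$. Since $I_{-1}$ contains only one of these two, each vertex belongs to just one segment.
\item $I_{-1}$ subtends an angle greater than $2\pi/3$ at the origin. The cosine of this angle is $-2/\sqrt{13}<-1/2$.
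\item The point $(0,-1)$ is interior to the convex hull of the pinwheel. It is interior to $I_{-1}$, and the hull contains points on both sides of that segment, namely the origin and $R^{-1}(5,-1)$.
\end{enumerate}
For $\delta>0$ define rectangles
\begin{align*}
A_\delta=[-1-\delta,5+\delta]\times[-1-\delta,-1+\delta],\qquad \Theta=[-3\delta,3\delta]\times[-1-3\delta,-1+3\delta].
\end{align*}
Fix $\delta<1/10$ so small that $A_{3\delta}$, $RA_{3\delta}$ and $R^2A_{3\delta}$ are disjoint, and so that for $|s+1|\leq\delta$ the segment $I_s$ subtends more than $2\pi/3$ and the convex hull of $I_s\cup RI_s\cup R^2I_s$ contains a fixed neighborhood of $\Theta$.

\begin{lemma}\label{pinwheellemma}
There is a constant $C_3$ such that every smooth convex $R$-invariant function $N$ on the disk $\{|y|<10\}$ satisfies
\begin{align*}
\int_\Theta\Delta N\;\leq\;C_3\int_{A_\delta}N_{y_1y_1}.
\end{align*}
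\end{lemma}

\begin{proof}
Choose $s$ with $|s+1|\leq\delta$ for which $e=\int_{I_s}N_{y_1y_1}\,dy_1$ is at most $(2\delta)^{-1}\int_{A_\delta}N_{y_1y_1}$. Let $l(y)=\langle\xi,y\rangle+l_0$ be the affine function tangent to $N$ at an endpoint of $I_s$. Then $N\geq l$ everywhere and $N\leq l+6e$ on $I_s$. By invariance,
\begin{align*}
l(R^{\pm1}y)\leq N(R^{\pm1}y)=N(y)\leq l(y)+6e\qquad(y\in I_s),
\end{align*}
that is, $\langle\xi,(R^{\pm1}-1)y\rangle\leq6e$. The maps $R-1$ and $R^{-1}-1$ are $\sqrt3$ times the rotations by $5\pi/6$ and $7\pi/6$. So the directions of the vectors $(R^{\pm1}-1)y$, $y\in I_s$, fill an arc longer than $2\pi/3+\pi/3=\pi$. It follows that $|\xi|\leq Ce$, with $C$ uniform in $s$.

Consequently $|N-l_0|\leq C'e$ on the convex hull of $I_s\cup RI_s\cup R^2I_s$. The lower bound comes from $N\geq l$, and the upper bound from convexity and invariance. If $\chi\geq0$ is a fixed cutoff function supported in this hull and equal to $1$ on $\Theta$, then $\int_\Theta\Delta N\leq\int(N-l_0)\Delta\chi\leq C''e$.
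\end{proof}

\subsection{The surface $\Sigma$}\label{sigmasubsection}

Write $(z,w)=x+iy$ with $x,y\in\R^2$, and extend $R$ complex linearly to $\C^2$. Let $\Lambda\subset\R^2$ be the lattice generated by $(100,0)$ and $R(100,0)=(-50,50\sqrt3)$. It is $R$-invariant, so $R$ acts on
\begin{align*}
X=\C^2/\Lambda=(\R^2/\Lambda)+i\R^2.
\end{align*}
Exponentiating the coordinates dual to the two generators identifies $X$ with $(\C^*)^2$. We call the resulting coordinates $\zeta_1,\zeta_2$. Note that $\zeta_2=\exp\big(2\pi iw/(50\sqrt3)\big)$ depends only on $w$. From now on, hulls of subsets of $X$ are taken in the space $\C^2$ with coordinates $\zeta_1,\zeta_2$.

Cover the torus $\R^2/\Lambda$ by finitely many translates of the square $[0,1]^2$, say $n_0$ of them. For each such square $\square$, the set $Q=\square+iA_\delta$ is the product of a closed rectangle in the $z$-plane and one in the $w$-plane. Moving all their sides outward by $\delta$ and by $2\delta$ gives open products $G'\times H'$ and $G\times H$. Put $F=G\cap\{|y_1|<3\delta\}$. These are data of the kind fixed in \S\ref{combsubsection}. The box $G\times H$ embeds in $X$, and
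\begin{align*}
G\times H\subset\{y\in A_{3\delta}\},\qquad F\times H\subset\{y\in\Theta\}.
\end{align*}

In each of the $n_0$ boxes take a comb satisfying Proposition~\ref{combproposition} with $\eta=1/(2n_0C_3)$. We use the freedom in the points $b_{jk}$ to make all their imaginary parts distinct, within each comb and between combs. The slit cylinders then lie in distinct level sets of $y_2$. Let $\Sigma^0\subset X$ be their union, and set
\begin{align*}
\Sigma=\Sigma^0\cup R\Sigma^0\cup R^2\Sigma^0.
\end{align*}
This is a finite union of disjoint totally real disks in $X_0=\{|y|<10\}\subset X$.

\section{$\Sigma$ is not rationally convex}\label{hullsection}

The combs bound $\Delta_zu$ over an arm of the pinwheel by a small multiple of the mass of $u$ over $\Theta$. The pinwheel bounds that mass by $\Delta_zu$ over the arm. We now put the two estimates together, using the averaging which defines the Ronkin function of an amoeba (see \cite{pr}).

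\begin{proposition}\label{vanishingproposition}
If a function $u$ on $X_0$ is adapted to $\Sigma$, then $dd^cu=0$ on $\{y\in\Theta\}$. In particular, no strictly plurisubharmonic function on $X_0$ is adapted to $\Sigma$.
\end{proposition}

\begin{proof}
The function $u+u\circ R+u\circ R^2$ is also adapted to $\Sigma$, and its complex Hessian dominates that of $u$. So we may assume that $u$ is $R$-invariant. The function
\begin{align*}
N(y)=\int_{\R^2/\Lambda}u(x+iy)\,dx
\end{align*}
is $R$-invariant. It is convex, being plurisubharmonic and independent of $x$. Derivatives in $x$ integrate to zero over the torus, so $N_{y_1y_1}=\int\Delta_zu\,dx$ and $\Delta N=\int\Delta u\,dx$. Let $m=\int_{\{y\in\Theta\}}\Delta u$, a finite number. Lemma~\ref{pinwheellemma} and Proposition~\ref{combproposition} give
\begin{align*}
m\;\leq\;C_3\int_{\{y\in A_\delta\}}\Delta_zu\;\leq\;C_3\sum_Q\int_Q\Delta_zu\;\leq\;C_3n_0\eta\,m\;=\;\frac m2.
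\end{align*}
Hence $m=0$, and a semipositive form with zero trace vanishes.
\end{proof}

\begin{corollary}\label{hullcorollary}
The rational hull of $\Sigma$ contains $\{y\in\Theta\}$.
\end{corollary}

\begin{proof}
Suppose that a polynomial $f(\zeta_1,\zeta_2)$ vanishes at a point $p$ of this set and nowhere on $\Sigma$. Convolve $\log|f|$ with a non-negative smooth kernel of small support which is positive at the origin. The result $u$ is smooth and plurisubharmonic. It is pluriharmonic near $\Sigma$, hence adapted to $\Sigma$, and $dd^cu\neq0$ at $p$. This contradicts Proposition~\ref{vanishingproposition}.
\end{proof}

\section{$\Sigma$ is Lagrangian for a taming form}\label{tamingsection}

Let $\Sigma_1,\dots,\Sigma_d$ be the components of $\Sigma$. A component of $\Sigma^0$ projects to the $y$-plane inside a horizontal segment $A_{3\delta}\cap\{y_2=s\}$, and different components have different heights $s$. Thus each $\Sigma_j$ projects into a segment
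\begin{align*}
S_j=R^{e_j}\big(A_{3\delta}\cap\{y_2=s_j\}\big),\qquad e_j\in\Z/3,
\end{align*}
and the pairs $(e_j,s_j)$ are distinct. We first construct a monotone map which, near each $S_j$, is the gradient of a convex function. The extension step is Minty's reduction to Kirszbraun's theorem \cite{minty}.

\begin{lemma}\label{monotonelemma}
There are strictly convex quadratic polynomials $q_j$, vectors $\nu_j$, a number $\eps>0$ and a smooth map $\nu:\R^2\to\R^2$ such that
\begin{itemize}
\item $q_j<0$ on $S_j$, and the ellipses $O_j=\{q_j\leq3\}$ are disjoint;
\item $\nu=\nu_j+\eps\nabla q_j$ on $\{q_j\leq2\}$;
\item $\langle D\nu(y)\,a,a\rangle>0$ for all $y$ and all $a\neq0$.
\end{itemize}
\end{lemma}

\begin{proof}
The rectangles $A_{3\delta}$ and $RA_{3\delta}$ are disjoint, so some vector $\xi$ satisfies $\langle\xi,y-y'\rangle>0$ for $y\in A_{3\delta}$ and $y'\in RA_{3\delta}$. Solve $v-Rv=\xi$ and put
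\begin{align*}
\nu_j=R^{e_j}\big(v+(0,\eps_0s_j)\big).
\end{align*}
For small $\eps_0>0$ we claim that
\begin{equation}\label{pairwise}
\langle\nu_j-\nu_k,\,y-y'\rangle>0\qquad\text{for }y\in S_j,\ y'\in S_k,\ j\neq k.
\end{equation}
If $e_j=e_k$, the left side equals $\eps_0(s_j-s_k)^2$. Otherwise we may assume that $e_k=e_j+1$, and then $\nu_j-\nu_k$ is close to $R^{e_j}\xi$. This proves the claim. Choose $q_j$ negative on $S_j$, with $O_j$ so close to $S_j$ that \eqref{pairwise} persists for $y\in O_j$ and $y'\in O_k$. In particular the $O_j$ are disjoint.

Define $\nu=\nu_j+\eps\nabla q_j$ on $O_j$. This map is Lipschitz on $O=\bigcup O_j$. For small $\eps>0$ there is $\gamma>0$ with
\begin{align*}
\langle\nu(y)-\nu(y'),\,y-y'\rangle\geq\gamma|y-y'|^2\qquad(y,y'\in O).
\end{align*}
Within one ellipse this is the convexity of $q_j$. Between two ellipses it follows from \eqref{pairwise} and compactness. Expanding the square shows that $\Phi(y)=y-t\nu(y)$ has Lipschitz constant less than $1$ on $O$ when $t>0$ is small. By Kirszbraun's theorem, $\Phi$ extends to $\R^2$ with the same constant.

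Mollify the extension, and patch the result with $\Phi$ by a cutoff function supported in the interior of $O$ and equal to $1$ on each $\{q_j\leq2\}$. If the mollification is fine enough, the resulting smooth map $\wt\Phi$ still has Lipschitz constant less than $1$. The map $\nu(y)=(y-\wt\Phi(y))/t$ is as required.
\end{proof}

Next we note that a single slit cylinder presents no obstruction.

\begin{lemma}\label{singlelemma}
For each $j$ there is a smooth function $\phi_j$ on $X$, strictly plurisubharmonic on $\{y\in O_j\}$, such that $d\phi_j=0$ at all points of $\Sigma_j$.
\end{lemma}

\begin{proof}
By symmetry we may assume that $\Sigma_j\subset\Sigma^0$. The coordinate $\zeta_2$ maps $\Sigma_j$ into a proper closed arc of a circle. Polynomials are dense in the continuous functions on such an arc, so the real parameter $t$ of the cylinder is a uniform limit of polynomials on $\Sigma_j$. Each level set of $t$ is a compact proper subset of a Jordan curve in a complex line, and is therefore polynomially convex. A compact set is polynomially convex as soon as the level sets of one real-valued uniform limit of polynomials are \cite[Theorem 1.2.16]{stout}. So $\Sigma_j$ is polynomially convex.

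It follows that there is a smooth plurisubharmonic function $\rho\geq0$ on $\C^2$ which vanishes on $\Sigma_j$ and is strictly plurisubharmonic elsewhere \cite[Theorem 1.3.8]{stout}. The squared distance to a slightly larger totally real surface is strictly plurisubharmonic near $\Sigma_j$. Cut it off away from $\Sigma_j$ and add a large multiple of $\rho$. The sum is strictly plurisubharmonic on the compact set $\{y\in O_j\}$, non-negative, and zero on $\Sigma_j$.
\end{proof}

\begin{proposition}\label{tamingproposition}
$\Sigma$ is Lagrangian for a symplectic form $\omega$ on $\C^2$ which tames $i$ and equals $\omega_\std$ outside a compact set.
\end{proposition}

\begin{proof}
Consider the $1$-form $\lam_0=-\langle\nu(y),dx\rangle$ on $X$. For a tangent vector $v=a+ib$ with $a,b\in\R^2$,
\begin{align*}
d\lam_0(v,iv)=\langle D\nu\,a,a\rangle+\langle D\nu\,b,b\rangle.
\end{align*}
So $d\lam_0$ tames $i$. On $\{q_j(y)\leq2\}$ we have
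\begin{align*}
\lam_0=-\langle\nu_j,dx\rangle+\eps\,d^cq_j.
\end{align*}
In this formula, replace $q_j$ by a regularized maximum of $q_j$ and $1+\eps'\phi_j$, with $\eps'>0$ small. The new function is strictly plurisubharmonic, equals $q_j$ near $\{q_j=2\}$, and equals $1+\eps'\phi_j$ on $\{q_j\leq0\}$. Doing so for every $j$ gives a $1$-form $\lam_1$ on $X$ whose differential tames $i$. The pullback of $\lam_1$ to $\Sigma_j$ is that of the closed form $-\langle\nu_j,dx\rangle$. Hence $\Sigma$ is Lagrangian for $d\lam_1$.

It remains to extend the form over the coordinate axes. The function
\begin{align*}
h=|\zeta_1|^2+|\zeta_2|^2-\log|\zeta_1\zeta_2|^2
\end{align*}
has compact sublevel sets in $X$, and $dd^ch=4\omega_\std$. Take $s>\max_\Sigma h$ and a function $\chi$ with compact support in $X$ which equals $1$ on $\{h\leq s+1\}$. For small $\theta>0$ the form
\begin{align*}
\omega=\theta\,d(\chi\lam_1)+\tfrac14\,dd^cg_{s,s+1}(h)
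\end{align*}
tames $i$. It equals $\theta\,d\lam_1$ near $\Sigma$ and $\omega_\std$ outside a compact subset of $X$, so it extends to $\C^2$.
\end{proof}

\section{Disks, balls and closed Lagrangians}\label{finalsection}

To join the components of $\Sigma$ we use a standard fact.

\begin{lemma}\label{disklemma}
Let $L$ be a non-empty Lagrangian submanifold of a connected symplectic $2n$-manifold, and let $\Sigma'$ be a finite union of disjoint closed Lagrangian $n$-balls. Then there is a compactly supported Hamiltonian diffeomorphism $f$ with $f(L)\supset\Sigma'$.
\end{lemma}

\begin{proof}
Choose equally many disjoint closed balls in $L$. The two collections are joined by a path of Lagrangian embeddings. Indeed, each ball can be shrunk into itself and then made linear in a Darboux chart. Small linear balls can be moved to any other position, because the configuration space of their centers and the space of linear Lagrangian embeddings $\R^n\to\R^{2n}$ are connected. Balls have trivial first cohomology, so this Lagrangian isotopy is exact and extends to a compactly supported Hamiltonian isotopy.
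\end{proof}

\begin{proof}[Proof of Theorem~\ref{maintheorem}]
Let $\omega$ be the form of Proposition~\ref{tamingproposition}. Applying Lemma~\ref{disklemma} to any open Lagrangian disk in $(\C^2,\omega)$, we obtain an open Lagrangian disk $\wt D\supset\Sigma$. Let $D\subset\wt D$ be a smooth closed disk containing $\Sigma$. It is totally real because $\omega$ tames $i$. Property (2) holds by construction, and (1) follows from Corollary~\ref{hullcorollary}.

For (3), identify $D$ with the unit disk in $\wt D\cong\R^2$, and let $\pi$ be the nearest point projection to $\wt D$, defined near $D$. Put
\begin{align*}
\phi=\dist(\cdot,\wt D)^2+\kappa(|\pi|^2),
\end{align*}
where $\kappa$ is smooth, vanishes on $(-\infty,1]$, and has positive derivative on $(1,\infty)$. The second term vanishes to infinite order along $D$. So $\phi$ is strictly plurisubharmonic on a neighborhood of $D$, and there $D=\{\phi\leq0\}$. It suffices to check condition (a) of Proposition~\ref{dualityproposition}.

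Let $\lam$ be a primitive of $\omega$ on $\C^2$. Its pullback to $\wt D$ is exact. Subtracting the differential of a function with suitable $1$-jet along $\wt D$, we may assume that $\lam$ vanishes, as a covector on $\C^2$, at every point of $D$. Then $|\lam|\leq C\dist(\cdot,D)$ near $D$. Let $\chi_\delta$ vanish near $D$, equal $1$ outside the $\delta$-neighborhood of $D$, and satisfy $0\leq\chi_\delta\leq1$ and $|d\chi_\delta|\leq C/\delta$. The forms $d(\chi_\delta\lam)$ are uniformly bounded, vanish on $D$, and converge pointwise to $\omega$ on $\C^2\setminus D$ as $\delta\to0$.

Now let $T$ be a compactly supported positive $(1,1)$-current on $\C^2$ which is closed on $\C^2\setminus D$. It has finite mass and annihilates each $d(\chi_\delta\lam)$. Dominated convergence gives $\int_{\C^2\setminus D}T\wedge\omega=0$. Since $\omega$ tames $i$, the current vanishes outside $D$. This is condition (a), and (3) follows.
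\end{proof}

\begin{proof}[Proof of Theorem~\ref{balltheorem}]
Keep the function $\phi$ of the previous proof. By Proposition~\ref{dualityproposition} there is a $1$-form $\lam$ on $\C^2$, with $d\lam$ taming $i$, which equals $d^c\phi$ on a neighborhood $U$ of $D$. We may shrink $U$ so that it misses some point $p\in r(D)$. For small $\delta>0$ the closure of $W=\{\phi<\delta\}$ lies in $U$. In tubular coordinates around $\wt D$ the radial derivative of $\phi$ is positive outside $D$, so $\ovl W$ is a smooth ball. It is not rationally convex, because its hull contains $p$. The form $\lam$ verifies condition (b) of Proposition~\ref{dualityproposition} for the function $\phi-\delta$. Hence nothing is attached to $\ovl W$.

A $C^2$-small perturbation of $W$ has the form $\{\phi+\psi<\delta\}$, where $\psi$ is $C^2$-small and compactly supported in $U$. Its closure still contains $D$ and misses $p$, and the form $\lam+d^c\psi$ verifies condition (b) for it.
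\end{proof}

\begin{proof}[Proof of Theorem~\ref{kahlertheorem}]
We first make a model in $\C^n=\C^2\times\C^{n-2}$. The form $\omega\oplus\omega_\std$ tames $i$, and $\wt D\times\R^{n-2}$ is Lagrangian for it. Choose in this Lagrangian a closed $n$-ball $D_n\supset\Sigma\times\{0\}$. By Lemma~\ref{infinitylemma}, $D_n$ is Lagrangian for a taming symplectic form $\omega_n$ which is standard outside a compact set.

Shrink $U$ to a coordinate ball centered at a point of $L$, on which $\Omega=dd^c\rho$ for a function $\rho$ vanishing at the center and positive elsewhere on $\ovl U$. Replace $\rho$ by a regularized maximum of $\rho$ and $\eps(1+|z|^2)$ with $\eps>0$ small. The new K\"ahler form is a constant multiple of $\omega_\std$ on a smaller ball $U'$, and it equals $\Omega$ outside a compact subset of $U$. Scale the model down until $D_n$, $X_0\times\{0\}$ and the support of $\omega_n-\omega_\std$ fit inside $U'$, and insert the appropriate multiple of $\omega_n$ there. We obtain a symplectic form $\Omega'$ on $Y$ which tames $J$, makes $D_n$ Lagrangian, and equals $\Omega$ outside a compact subset of $U$.

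The segment from $\Omega$ to $\Omega'$ consists of taming forms, and $H^2_c(U;\R)=0$. Moser's argument gives a diffeomorphism $f_1$, isotopic to the identity with support in $U$, such that $f_1^*\Omega'=\Omega$. Lemma~\ref{disklemma}, applied in $(U,\Omega')$, gives a Hamiltonian diffeomorphism $f_2$ with $f_2(f_1(L))\supset D_n$. Put $f=f_2\circ f_1$. Then $\Omega=f^*\Omega'$ tames $f^*J$.

Suppose that $L$ is Lagrangian for a K\"ahler form on $(Y,f^*J)$. Then $D_n\subset f(L)$ is Lagrangian for a K\"ahler form on $(Y,J)$. This form has a potential on the ball $U$, whose restriction to $X_0\times\{0\}$ is strictly plurisubharmonic and adapted to $\Sigma$. That is impossible by Proposition~\ref{vanishingproposition}.
\end{proof}

\begin{remark}
Take $Y=\C^2$ and let $L$ be any closed Lagrangian surface, for instance the Clifford torus. The totally real surface $f(L)$ contains a copy of $\Sigma$, so its rational hull has interior. On the other hand it is Lagrangian for a taming form. By Stokes' theorem, no Riemann surface is attached to it along a null-homologous boundary. The answer to Question~\ref{mainquestion} for Riemann surfaces is thus negative for unknotted tori in $\C^2$, although by \cite{dg} it is positive for unknotted tori in the sphere.
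\end{remark}

\end{document}
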